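\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{fact}[definition]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\RP}{\R\mathbf{P}^2}
\newcommand{\Mt}{\tilde{M}}
\newcommand{\Mh}{\hat{M}}
\newcommand{\ft}{\tilde{f}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
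\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\rad}{\mathfrak{r}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title[Partially hyperbolic diffeomorphisms of contact type]{Partially hyperbolic diffeomorphisms of contact type in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in every odd dimension and without any recurrence assumption, the partially hyperbolic diffeomorphisms with smooth invariant distributions for which $E^s\oplus E^u$ is a contact distribution. They always preserve a smooth volume. Up to a finite power and a finite covering, they are time maps of algebraic contact-Anosov flows or affine automorphisms of nil-manifolds. In dimension three, we show moreover that the smoothness of the central distribution follows from that of $E^s$ and $E^u$.
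\end{abstract}

\maketitle

\section{Introduction}

The invariant distributions of a hyperbolic dynamical system are usually no better than H\"older continuous, and their smoothness is expected to reveal an algebraic origin. For contact flows this expectation is a theorem, due to Ghys in dimension three and to Benoist, Foulon and Labourie in general.

Let $X$ be the geodesic vector field of a closed locally symmetric space of negative curvature, and $\eta$ a closed one-form on its unit tangent bundle with $1+\eta(X)>0$. A flow which, up to finite coverings, is smoothly conjugate to the flow of such a field $X/(1+\eta(X))$ will be called an \emph{algebraic contact-Anosov flow}.

\begin{theorem}[\cite{Gh,BFL}]\label{thm:BFL}
If the Reeb flow of a contact form on a closed connected manifold is Anosov, with smooth stable and unstable distributions, then it is an algebraic contact-Anosov flow.
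\end{theorem}

We are concerned with the same question in discrete time.

\begin{definition}
A diffeomorphism $f$ of a closed manifold $M$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $\T M=E^s\oplus E^c\oplus E^u$ into non-zero distributions and an integer $k\geq1$ such that
\[
\|\D f^k v^s\|<\min(1,\|\D f^kv^c\|),\qquad \max(1,\|\D f^kv^c\|)<\|\D f^kv^u\|
\]
for all unit vectors $v^*\in E^*$ based at a common point. It is \emph{of contact type} if $E^s\oplus E^u$ is a smooth contact distribution.
\end{definition}

Mion-Mouton obtained the following counterpart of Ghys's theorem.

\begin{theorem}[\cite{MM}]\label{thm:MM}
Let $f$ be a partially hyperbolic diffeomorphism of contact type of a closed, connected, orientable three-manifold $M$. Assume that $E^s$, $E^c$ and $E^u$ are smooth, and that every point is non-wandering. Then either a power of $f$ is smoothly conjugate to a time map of an algebraic contact-Anosov flow, or $f$ lifts, by a covering of order at most $4$, to an affine automorphism of a compact quotient of the Heisenberg group.
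\end{theorem}

\subsection{Principal results}

Let $N$ be a simply connected nilpotent Lie group and $\Delta$ a lattice of $N$. An \emph{affine automorphism} of the nil-manifold $\Delta\backslash N$ is a diffeomorphism induced by the composition of an automorphism of $N$ with a translation. Hyperbolic matrices of $\mathrm{Sp}_{2n}(\Z)$ give in this way partially hyperbolic diffeomorphisms of contact type, on quotients of the Heisenberg group of dimension $2n+1$.

Our main result removes from Theorem \ref{thm:MM} both the restriction on the dimension and the hypothesis on non-wandering points.

\begin{theoremintro}\label{thm:A}
Let $f$ be a partially hyperbolic diffeomorphism of contact type of a closed connected manifold $M$ of dimension $2n+1$, whose distributions $E^s$, $E^c$ and $E^u$ are smooth. Then $f$ preserves a smooth volume, for which it is ergodic, and one of the following holds.
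\begin{enumerate}
\item A positive power of $f$ is a non-zero time map of an algebraic contact-Anosov flow of $M$.
\item A finite covering of $M$ is a nil-manifold $\Delta\backslash N$, to which a positive power of $f$ lifts as an affine automorphism. The three distributions are left-invariant on $N$, and $E^c$ is given by the center of $N$.
\end{enumerate}
\end{theoremintro}

In dimension three, the hypothesis on $E^c$ is superfluous as well.

\begin{theoremintro}\label{thm:B}
Let $f$ be a partially hyperbolic diffeomorphism of contact type of a closed connected three-manifold. If $E^s$ and $E^u$ are smooth, then $E^c$ is smooth, $f$ preserves a smooth volume, and the conclusion of Theorem \ref{thm:MM} holds.
\end{theoremintro}

The contact condition alone does not produce an invariant volume. Indeed, take a time map of a negatively curved geodesic flow having a fixed point $x$. Compose it with a contactomorphism close to the identity, which fixes $x$ and does not preserve the contact form at $x$. The result is partially hyperbolic of contact type, but its Jacobian at $x$ is not $1$.

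For $n\geq2$, we do not know whether the smoothness of $E^c$ can be omitted from Theorem \ref{thm:A}. It can if $f$ is assumed to preserve a smooth volume, since $E^c$ is then the Reeb direction of the contact form normalized by this volume.

Let us compare these statements with earlier work. In dimension three, classifications were obtained in \cite{CPH,AM} when the differential is constant in a global frame. Falbel, Mion-Mouton and Veloso \cite{FMV} treated the three-dimensional structures $(E^s,E^u)$ that come with an invariant contact form. The closest result is due to Leguil, Xu and Zhang \cite{LXZ}. For a \emph{volume-preserving} partially hyperbolic diffeomorphism of a \emph{three-manifold}, they show that a Lipschitz distribution $E^s\oplus E^u$ is smooth, and is either integrable or contact. They classify the contact case, and find the algebraic models when $E^s$ and $E^u$ are $C^{1+\mathrm{Lip}}$. Their regularity assumptions are weaker than ours, whereas the invariant volume, which they assume, is one of our conclusions. In higher dimension, Almeida \cite{Al} obtains homogeneous models for Anosov actions of $\R^k$ with smooth distributions and an invariant pseudo-Riemannian metric. This again presupposes an invariant volume.

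\subsection{The automorphisms of the invariant splitting}

As in \cite{BFL} and in the work of Benoist and Labourie \cite{BL} on Anosov diffeomorphisms, we study the Lie group $G$ of automorphisms of the splitting on the universal cover. These papers and \cite{MM} start from a dense orbit and Gromov's open-dense theorem \cite{Gr}. Without recurrence this is not available. We use instead that the curvature invariants are polynomial along stable and unstable geodesics, a phenomenon familiar from the theory of normal forms. The group generated by the corresponding flows then produces global automorphisms. Spatzier and Vinhage \cite{SV} use such groups to build homogeneous structures for abelian actions.

The structure of $G$ is determined by moving a fixed point with the Weyl group. The idea that the new fixed points must have the right dynamical type goes back to \cite{BFL,BL}. Its use with Cartan projections, in Section \ref{sec:red}, is akin to arguments on proper actions of corank one, see \cite{KT}. The last step in the construction of the invariant volume is inspired by \cite{HHU}.

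\subsection{Organization of the paper}

Section \ref{sec:conn} introduces an invariant connection and two criteria for the existence of an invariant volume. Sections \ref{sec:aut} and \ref{sec:inf} study $G$ and its Lie algebra, and separate a nilpotent case from a reductive one. The nilpotent case is described in Section \ref{sec:nil}, and this description yields the invariant volume in Section \ref{sec:vol}. The reductive case is treated in Section \ref{sec:red}. Section \ref{sec:three}, which is independent of Sections \ref{sec:aut} to \ref{sec:red}, proves the smoothness of $E^c$ in dimension three. Both theorems are deduced in Section \ref{sec:concl}.

\subsection*{Conventions and notations}

Smooth means $C^\infty$, diffeomorphisms are smooth, and a volume is a positive density. We write $\xi=E^s\oplus E^u$, and $\F^s$, $\F^u$ for the stable and unstable foliations. The universal cover of $M$ is $\Mt$, its deck group is $\Gamma$, and $\ft$ is a lift of $f$. Other lifted objects keep their names, and norms refer to a fixed Riemannian metric of $M$. The identity component of a Lie group $G$ is $G^0$. The letter $C$ stands for constants that may change from line to line.

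\section{Invariant connection and invariant volumes}\label{sec:conn}

Until the end of Section \ref{sec:red}, $f$ satisfies the hypotheses of Theorem \ref{thm:A}. Passing to a double cover or to $f^2$, we assume that $f$ preserves an orientation of $E^c$.

\subsection{The connection}

Let $p^s,p^c,p^u$ be the projections of the splitting. Being integrable, $E^s$ and $E^u$ are isotropic for the non-degenerate form $(X,Y)\mapsto p^c[X,Y]$ of $\xi$. They thus have rank $n$, and there are canonical isomorphisms
\begin{equation}\label{eq:levi}
E^s\simeq\Hom(E^u,E^c),\quad E^u\simeq\Hom(E^s,E^c),\quad \det E^s\otimes\det E^u\simeq(E^c)^{\otimes n}.
\end{equation}
In particular $\det\T M\simeq(E^c)^{\otimes(n+1)}$.

If $X$ and $Y$ are sections of two different summands $E^i$ and $E^j$, put $\nabla_XY=p^j[X,Y]$. The three isomorphisms \eqref{eq:levi} then define, respectively, the derivative of $E^s$ along $E^s$, of $E^u$ along $E^u$, and of $E^c$ along $E^c$. We obtain a smooth connection $\nabla$ for which the splitting is parallel. Every diffeomorphism preserving the splitting preserves $\nabla$. This is a variant of Kanai's connection \cite{Kan} which requires no contact form.

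\begin{lemma}\label{lem:transport}
Geodesics tangent to $E^s$ or $E^u$ are complete. There is $C$ such that, for $v\in E^s\cup E^u$, the parallel transport $\tau_v$ along $(\exp tv)_{0\leq t\leq1}$ satisfies $\|\tau_v^{\pm1}\|\leq C(1+\|v\|)^C$.
\end{lemma}

\begin{proof}
By compactness, $\tau_v^{\pm1}$ is defined and bounded for $\|v\|\leq\varepsilon$. In general $\|\D f^kv\|\leq\varepsilon$ for some $k\in\Z$ with $|k|\leq C\log(2+\|v\|)$. Since $f$ is affine, $\exp v$ is defined and $\tau_v=\D f^{-k}\circ\tau_{\D f^kv}\circ\D f^k$.
\end{proof}

We will use the orbit theorem several times.

\begin{theorem}[\cite{Su}]\label{thm:orbit}
Let $\mathcal X$ be a family of complete vector fields on a manifold, and $\Pc$ the group generated by their flows. The orbits of $\Pc$ are connected immersed submanifolds, whose tangent spaces are spanned by the fields $w_*X$, for $w\in\Pc$ and $X\in\mathcal X$. If $\mathcal X$ is bracket-generating, the orbits are the connected components of the manifold.
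\end{theorem}

In the bracket-generating case, choose fields $w_*X$ forming a basis at a point $z$, and let $w(t)\in\Pc$ be the composition of their flows at times $t=(t_1,\dots,t_d)$. Then $w(0)=\mathrm{id}$, and $t\mapsto w(t)z$ is a local diffeomorphism at $0$. We call $w(t)$ a \emph{local section at $z$}. The theorem applies to the sections of $E^s$ and $E^u$, so a non-empty subset of $\Mt$ saturated by $\F^s$ and $\F^u$ is equal to $\Mt$.

\subsection{Invariant volumes}

We say that $f$ is \emph{conservative} if it preserves an absolutely continuous probability measure. This property is unaffected by finite powers and finite coverings.

\begin{proposition}\label{prop:mautner}
If $f$ is conservative, its absolutely continuous invariant probability is unique, hence ergodic, and is a smooth volume. Moreover $f$ preserves a contact form $\theta$ of kernel $\xi$. The Reeb field $R$ of $\theta$ spans $E^c$, and its flow $(\varphi^t)$ commutes with $f$ and preserves the splitting.
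\end{proposition}

\begin{proof}
This is a form of Mautner's argument. The map $f$ acts unitarily on $L^2$ half-densities, and fixes the square root $\psi$ of the measure. For a section $X$ of $E^s$, let $U_X$ be the bounded operator on half-densities given by parallel transport along the trajectories of $X$ during time one. The operators $U_{f^k_*X}$ are unitarily conjugate to $U_X$, so they are uniformly bounded. Since $f^k_*X\to0$ uniformly, they converge to the identity on continuous half-densities, and therefore strongly. Hence
\[
\|U_X\psi-\psi\|=\|U_{f^k_*X}\psi-\psi\|\longrightarrow0 .
\]
Applying this to the multiples of $X$ gives $\nabla_X\psi=0$ in the sense of distributions. The same holds for sections $Y$ of $E^u$, so $\nabla_{[X,Y]}\psi$ is the product of $\psi$ by a curvature term. Thus all first derivatives of $\psi$ are smooth multiples of $\psi$, and $\psi$ is smooth. As it is parallel along $\F^s$ and $\F^u$, it vanishes nowhere and is unique.

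Let $\theta$ be the form of kernel $\xi$, positive on $E^c$, such that $|\theta\wedge(d\theta)^n|=\psi^2$. It is $f$-invariant, and so is $R$. A bounded invariant vector field has no component in $E^s$ or $E^u$, so $R$ spans $E^c$. Consequently $E^s$ (respectively $E^u$) is the set of vectors whose forward (respectively backward) iterates tend to $0$, and is preserved by $\varphi^t$.
\end{proof}

A \emph{$u$-Gibbs state} is an invariant probability whose conditional measures on the plaques of $\F^u$ are absolutely continuous. These conditional measures are then equivalent to the Lebesgue measures of the plaques, so the support is $\F^u$-saturated. Every non-empty compact invariant $\F^u$-saturated set carries an ergodic $u$-Gibbs state. For these facts see \cite{PS} and \cite[\S11.2]{BDV}.

\begin{lemma}\label{lem:gibbs}
If an ergodic $u$-Gibbs state $\mu$ has zero central exponent, then $f$ is conservative.
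\end{lemma}

\begin{proof}
By \cite[Theorem A]{LY}, an ergodic measure of a $C^2$ diffeomorphism has absolutely continuous conditionals on its Pesin unstable manifolds if and only if its entropy is the sum of its positive exponents. Here the Pesin manifolds are the leaves of $\F^u$ and $\F^s$, and the sum of all exponents vanishes by \eqref{eq:levi}. Hence $\mu$ is also a $u$-Gibbs state of $f^{-1}$. The flows tangent to $E^u$ or to $E^s$ therefore preserve the measure class of $\mu$.

Let $w(t)$ be a local section at $x_0\in M$ for these flows. For $t$ in a small cube and all $x$ in a neighbourhood $O$ of $x_0$, the map $t\mapsto w(t)x$ is a local diffeomorphism. If a Borel set $E$ is Lebesgue-null, Fubini's theorem gives $\mu(O\cap w(t)^{-1}E)=0$ for almost all small $t$. Then $\mu(E\cap w(t)O)=0$, and $w(t)O$ is a neighbourhood of $x_0$. Thus $\mu(E)=0$.
\end{proof}

\section{The automorphism group}\label{sec:aut}

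If $f$ is not conservative, we put $\theta=0$, $R=0$ and $\varphi^t=\mathrm{id}$. In both cases, let $G$ be the group of diffeomorphisms of $\Mt$ preserving $E^s$, $E^c$, $E^u$ and $\theta$. It is a closed subgroup of the affine group of $\nabla$, hence a Lie group, and its elements are determined by their one-jet at any point \cite[Chapter II]{Ko}. It contains $\Gamma$ and $\ft$, and $(\varphi^t)$ is central in $G$. We view the elements of its Lie algebra $\g$ as vector fields on $\Mt$.

\subsection{Orbits}

Let $\Mh\to\Mt$ be the bundle of frames adapted to the splitting, with structure group $L=\GL_n(\R)\times\GL_1(\R)\times\GL_n(\R)$. It is parallelized by the fundamental fields of $L$ and the standard horizontal fields $X_v$, for $v\in\R^n\oplus\R\oplus\R^n$. Call \emph{elementary} the fundamental fields, and the fields $X_v$ with $v$ in the first or in the last summand. They are complete by Lemma \ref{lem:transport}, and bracket-generating because $\xi$ is contact. Let $\Pc$ be the group generated by their flows.

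Let $\I$ be the vector space of functions on $\Mh$ spanned by the components of $\theta$, of the torsion, of the curvature, and of all their covariant derivatives.

\begin{lemma}\label{lem:poly}
The space $\I$ is invariant under $\Pc$.
\end{lemma}

\begin{proof}
It is invariant under $L$ and under the derivations $X_v$. Let $S$ be one of the tensors defining $\I$. The tensor $\nabla^jS$ is bounded and $f$-invariant. So for a unit vector $v\in E^s$ and all $k\geq0$,
\[
\|(\nabla^jS)(v,\dots,v)\|\leq C_j\,\sigma^{jk}\Lambda^k,
\]
where $\sigma<1$ and $\Lambda$ do not depend on $j$. The left-hand side thus vanishes for large $j$. The same holds for $E^u$. An elementary field $X_v$ therefore acts locally nilpotently on $\I$, and the composition of $\phi\in\I$ with its flow is the finite sum $\sum_j t^jX_v^j\phi/j!$.
\end{proof}

\begin{proposition}\label{prop:equiv}
Two frames $z,z'\in\Mh$ are in the same $G$-orbit if and only if $\phi(z)=\phi(z')$ for all $\phi\in\I$.
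\end{proposition}

\begin{proof}
The condition is clearly necessary. Assume it holds, and let $O\subset\Mh\times\Mh$ be the orbit of $(z,z')$ under the diagonal action of $\Pc$. By Lemma \ref{lem:poly}, the condition holds for every $(z_1,z_1')\in O$.

The structure functions of the parallelism are constant or belong to $\I$. Read in the parallelism, the differential of an elementary flow solves a linear differential equation whose coefficients are structure functions along the trajectory. It follows that $\D_{z_1}w$ and $\D_{z_1'}w$ have the same matrix, for all $w\in\Pc$ and $(z_1,z_1')\in O$. By Theorem \ref{thm:orbit}, the tangent vectors of $O$ then have the same coordinates in both factors, and all coordinates occur. So the two projections of $O$ are local diffeomorphisms onto components of $\Mh$.

They are coverings. Indeed, if $w(t)$ is a local section at $z_1$ with $t$ in a small cube, then $(t,o)\mapsto w(t)o$, for $o$ in the fiber of $z_1$, is a local trivialization. As $O$ is invariant under $L^0$, we obtain two coverings $O/L^0\to\Mt$, which are diffeomorphisms because $\Mt$ is simply connected. Hence $O$ is the graph of an $L^0$-equivariant diffeomorphism preserving the parallelism. It preserves the canonical form, so it is the differential of a diffeomorphism $g$ of $\Mt$. This diffeomorphism preserves adapted frames and the components of $\theta$. Thus $g\in G$, and $gz=z'$.
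\end{proof}

\begin{corollary}\label{cor:orbits}
The stabilizer in $G$ of a point $x$ is a real algebraic subgroup of $\GL(\T_x\Mt)$, which acts algebraically on $\g$. The orbits of $G$ in $\Mt$ are locally closed.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:equiv}, the stabilizer of $x$ is the stabilizer in $L$ of a family of tensors. The map $V\mapsto(V(x),\nabla V(x))$ embeds $\g$ equivariantly in $\T_x\Mt\oplus\mathrm{End}(\T_x\Mt)$. This proves the first claim.

By Lemma \ref{lem:poly} and $L$-invariance, the differentials of the functions of $\I$ span a space of constant dimension. So on a neighbourhood $O$ of a frame $z$, all of $\I$ is a function of finitely many of its elements. Include these in an $L$-equivariant map $\kappa$ from $\Mh$ to a finite-dimensional tensor representation. Choose a compact neighbourhood $L_1$ of the identity with $zL_1\subset O$. Orbits of algebraic actions are embedded, so $\kappa(zL_1)$ is a neighbourhood of $\kappa(z)$ in its $L$-orbit. By Proposition \ref{prop:equiv}, $GzL$ therefore coincides near $z$ with the closed set $\kappa^{-1}(\kappa(zL_1))$.
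\end{proof}

In particular the orbits are embedded submanifolds, and two orbits with the same closure are equal.

\begin{proposition}\label{prop:closed}
The group $G$ has a closed $\F^u$-saturated orbit. If $f$ is conservative, $G$ is transitive.
\end{proposition}

\begin{proof}
Since $M$ is compact, there is a minimal element $Y$ among the non-empty, closed, $G$-invariant and $\F^u$-saturated subsets of $\Mt$. Let $\mu$ be an ergodic $u$-Gibbs state on $\Gamma\backslash Y$. Let $x\in Y$ lift a point of $\supp\mu$ whose $\alpha$-limit set is $\supp\mu$. Every $y\in\F^u(x)$ also lifts such a point, so $Gx$ and $Gy$ have the same closure, and $y\in Gx$. Hence $Gx$ is $\F^u$-saturated, and its closure is $Y$ by minimality. The set $Y\setminus Gx$ is then closed, invariant and saturated, so it is empty.

If $f$ is conservative, let $x$ lift a point whose forward and backward orbits are both dense. The same argument shows that $Gx$ is saturated by $\F^u$ and by $\F^s$.
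\end{proof}

\subsection{Tame sequences}

Fix $p\in\Mt$, with stabilizer $H$. For $g\in G$ and $y\in\Mt$, put $|g|_y=\max(\|\D_yg\|,\|(\D_yg)^{-1}\|)$.

\begin{definition}
A sequence $(g_j)_{j\geq1}$ in $G$ is \emph{tame} if it is a termwise product of finitely many sequences, each of which is either relatively compact in $G$, or contained in $H$ with $|\cdot|_p$ bounded by a polynomial in $j$.
\end{definition}

\begin{lemma}\label{lem:tame}
If $(g_j)$ is tame, then $|g_j|_y$ is polynomially bounded for every $y\in\Mt$.
\end{lemma}

\begin{proof}
We claim that for $y$ in a given compact set, $|g|_y\leq C|g|_p^C$ for all $g\in G$. By transitivity of $\Pc$ and the existence of local sections, such points are joined to $p$ by a bounded number of geodesic segments tangent to $E^s$ or $E^u$, with bounded initial velocities. For one segment, from $y'$ to $y''=\exp v$, we have $\D_{y''}g=\tau_{\D g(v)}\circ\D_{y'}g\circ\tau_v^{-1}$. Lemma \ref{lem:transport} gives $|g|_{y''}\leq C|g|_{y'}^C$, which proves the claim.

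Now $|gh|_p\leq|g|_p|h|_p$ for $h\in H$, and $|gc|_p\leq|g|_{cp}|c|_p\leq C|g|_p^C$ for $c$ in a compact subset of $G$. The lemma follows by induction on the number of factors, and one more use of the claim.
\end{proof}

\section{The infinitesimal model}\label{sec:inf}

We first choose the base point $p$.

\begin{proposition}\label{prop:base}
There are a point $p\in\Mt$ with closed orbit and stabilizer $H$, and an element $F\in H^0$ normalizing $\Gamma$, with the following properties.
\begin{enumerate}
\item $F$ uniformly contracts $E^s$ and uniformly expands $E^u$.
\item $\T_p(Gp)$ contains $E^u(p)\oplus E^c(p)$.
\item If $f$ is not conservative, $F$ lifts a positive power of $f$, and its eigenvalue on $E^c(p)$ is not of modulus one.
\end{enumerate}
\end{proposition}

\begin{proof}
As $H$ has finitely many components, it is enough to find $F$ in $H$.

If $f$ is conservative, then $Gp=\Mt$ for every $p$, and we use the usual closing argument. Let $x\in M$ be recurrent. For suitable large $k$, $f^k$ maps a small stable disc centered at $x$ very close to $x$. Projecting back to this disc along the foliation tangent to $E^u\oplus E^c$, we obtain a map of the disc with a fixed point $y$. So $\varphi^tf^k$ preserves $\F^u(y)$ for some $|t|\leq1$. For $k$ large, this map uniformly contracts $E^s$ and expands $E^u$, and thus has a fixed point in $\F^u(y)$. We take for $F$ a lift having a fixed point.

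If $f$ is not conservative, let $Z\subset M$ be the projection of the orbit given by Proposition \ref{prop:closed}. It is a compact invariant submanifold, and carries an ergodic $u$-Gibbs state. By Lemma \ref{lem:gibbs}, this measure has no zero exponent. A $C^2$ diffeomorphism of a compact manifold with such a measure has a hyperbolic periodic point \cite[Main Lemma]{Kat}. Apply this to $f|_Z$, and lift the point to $p$ and the return map to $F\in H$.

The three blocks of $\D_pF$ have disjoint spectra, so $\T_p(Gp)$ is the sum of its intersections with them. If it did not contain $E^c(p)$, then by homogeneity $Z$ would be tangent to $\xi$, hence of dimension at most $n$. We would have $\T Z=E^u$, and a power of $f$ would increase the total volume of $Z$. This proves (2), and (3) follows since the periodic point is hyperbolic in $Z$.
\end{proof}

By (2) and \eqref{eq:levi}, \emph{$H$ acts faithfully on $\g/\h\simeq\T_p(Gp)$, and an element of $\h$ which is nilpotent on $\g/\h$ is nilpotent on $\T_p\Mt$.}

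Write the Jordan decomposition of $F$ in $H$ as
\[
F=F_eF_u\exp(a),
\]
with commuting factors, $F_e$ elliptic, $F_u$ unipotent, and $a\in\h$ diagonalizable over $\R$. The sequence $(F_e^jF_u^j)$ is tame. Let $\g=\g_-\oplus\g_0\oplus\g_+$ be the decomposition according to the sign of the eigenvalues of $\ad a$. The kernel of $a$ in $\T_p\Mt$ is $\R R(p)$, so
\begin{equation}\label{eq:g0}
\g_0\subset\h+\R R .
\end{equation}
Let $\rad=\rad_-\oplus\rad_0\oplus\rad_+$ be the solvable radical of $\g$, and let $\m$ be the ideal of $\g$ generated by $\rad_-+\rad_+$. As $\m\subset[\g,\rad]$, it is nilpotent and its elements are $\ad$-nilpotent on $\g$.

\begin{lemma}\label{lem:m}
If $V_j\in\m$ is polynomially bounded, then $(\exp V_j)$ is tame.
\end{lemma}

\begin{proof}
Suppose that $[a,V]=\lambda V$ with $\lambda\neq0$, and let $t_j\in\R$ be polynomially bounded. With $h_j=\exp(\lambda^{-1}\log(1+|t_j|)\,a)$, we have
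\[
\exp(t_jV)=h_j\exp\Big(\frac{t_j}{1+|t_j|}V\Big)h_j^{-1},
\]
which is tame. The same then holds for the conjugates of $V$. So $\m$ has a basis $(Y_i)$ such that all the sequences $(\exp t_jY_i)$ are tame.

We conclude by descending induction on the lower central series $(\m^r)$. Modulo $\m^{r+1}$, an element $V\in\m^r$ is a sum of brackets $[t Y_{i_1},[Y_{i_2},\dots,Y_{i_r}]]$, with coefficients $t$ linear in $V$. The product of the corresponding group commutators is $\exp(V)\exp(V')$, where $V'\in\m^{r+1}$ is polynomial in $V$.
\end{proof}

When $f$ is conservative, put $\theta_p(V)=\theta(V(p))$ for $V\in\g$. This linear form is $\Ad(H)$-invariant. Since $V$ preserves $\theta$, we have $\iota_Vd\theta=-d(\theta(V))$. Hence an element of $\g$ everywhere tangent to $\xi$ is zero, an element everywhere tangent to $E^c$ belongs to $\R R$, and
\begin{equation}\label{eq:dtheta}
\theta_p([V,V'])=\pm\, d\theta(V(p),V'(p)).
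\end{equation}

\begin{lemma}\label{lem:dichotomy}
Assume that $f$ is conservative. If $\m=0$, then $\rad=\R R$. If $\m\neq0$, then $R\in\h+\m$, and $(\varphi^{jt})_j$ is tame for every $t\in\R$.
\end{lemma}

\begin{proof}
If $\m=0$, then $\rad\subset\g_0$ is tangent to $E^c$ at $p$. It is so everywhere, because $\rad$ is an ideal and $G^0$ is transitive. Thus $\rad=\R R$.

If $\m\neq0$, the same reasoning shows that $\theta_p$ does not vanish on $\m$. As it vanishes on $\g_\pm$, there is $V\in\m\cap\g_0$ with $\theta_p(V)=1$. By \eqref{eq:g0}, $R-V$ belongs to $\h$. It is $\ad$-nilpotent, hence nilpotent on $\T_p\Mt$. So $\varphi^{jt}=\exp(jtV)\exp(jt(R-V))$ is tame.
\end{proof}

We say that we are in the \emph{reductive case} if $f$ is conservative and $\m=0$, and in the \emph{nilpotent case} otherwise.

\section{The nilpotent case}\label{sec:nil}

Put $Z_0=G^0p$ and $\Gamma_0=\Gamma\cap G^0$. The orbit $Gp$ projects to a compact submanifold of $M$, so the stabilizer in $\Gamma$ of its component $Z_0$ acts cocompactly on $Z_0$. This stabilizer lies in $G^0H$, in which $G^0$ has finite index. Hence $\Gamma_0$ acts cocompactly on $Z_0$, and is finitely generated. This section establishes the following description.

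\begin{proposition}\label{prop:nil}
In the nilpotent case, there is a closed, simply connected nilpotent subgroup $N$ of $G^0$, with Lie algebra $\n$, such that:
\begin{enumerate}
\item $N$ acts freely and properly on $\Mt$, and transitively on $Z_0$;
\item $\Delta=\Gamma\cap N$ is a lattice of $N$, of finite index in $\Gamma_0$;
\item every element of $G^0$ normalizing $\Gamma$ normalizes $N$;
\item $\ad\n$ is the Lie algebra of the Zariski closure of $\Ad(\Gamma_0)$ in $\GL(\g)$.
\end{enumerate}
\end{proposition}

\subsection{Structure of the group}

\begin{lemma}\label{lem:levi}
$\g=\h+\m$.
\end{lemma}

\begin{proof}
The semisimple derivation $\ad a$ preserves a Levi subalgebra $\s$ \cite{Mo}. So $a=a_1+a_2$, where $a_1$ belongs to a Cartan subspace $\fa$ of $\s$, and $a_2$ centralizes $\s$. Let $S\subset G^0$ be the connected subgroup with Lie algebra $\s$, and let $w\in S$ range over representatives of the Weyl group of $\fa$.

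The elements $\Ad(w^{-1})a=w^{-1}a_1+a_2$ commute with each other and with $a$. By \eqref{eq:g0}, they can be written $b_w+t_wR$, with commuting $b_w\in\h$. Then
\[
F^jw=g_j\exp(jb_w),\qquad\text{where } g_j=F_e^jF_u^j\,w\,\varphi^{jt_w}.
\]
The sequence $(g_j)$ is tame by Lemma \ref{lem:dichotomy}. Differentiate at $p$, and use Lemma \ref{lem:tame} and Proposition \ref{prop:base}(1). We find that the eigenvalues of $b_w$ have negative real part on $E^s(p)$, and positive real part on $E^u(p)$.

Since the $b_w$ commute, their average $b$ has the same property. The Weyl group has no non-zero fixed vector in $\fa$, so $b\in a_2+\R R$, and $b$ centralizes $\s$. Hence $\s$ is tangent to $E^c$ at $p$, and $S$ preserves the central leaf of $p$. It acts on this curve by affine transformations of $\nabla$, which form a solvable Lie algebra. Thus $\s\subset\h$.

Finally $\g=\s+\rad_0+\rad_-+\rad_+\subset\h+\R R+\m$, and $R\in\h+\m$.
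\end{proof}

Let $U$ be the simply connected group with Lie algebra $\m$. By Corollary \ref{cor:orbits}, $U\rtimes H^0$ is the identity component of a real linear algebraic group, in which $U$ is unipotent. By Lemma \ref{lem:levi}, the natural morphism $q\colon U\rtimes H^0\to G^0$ is onto.

\begin{lemma}\label{lem:alg}
The manifold $Z_0$ is contractible. The group $G^0$ is the identity component of a real linear algebraic group, in such a way that $q$ and $\Ad$ are algebraic.
\end{lemma}

\begin{proof}
We have $Z_0=U/U_p$, and we claim that the stabilizer $U_p$ is connected. If $f$ is conservative, this holds because $Z_0=\Mt$ is simply connected. Otherwise, consider $U_p/U_p^0$ as a discrete subgroup of the simply connected nilpotent group $\mathrm{Nor}_U(U_p^0)/U_p^0$. It is preserved, hence fixed pointwise, by the automorphisms $\exp(t\ad a)$. These have no non-trivial common fixed point, since $\ad a$ is invertible on $\m/(\m\cap\h)$. This proves the claim, and the contractibility of $Z_0$.

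The kernel of $q$ is thus $\{(\exp V,\exp(-V)) : V\in\m\cap\h\}$. The elements of $\m\cap\h$ are nilpotent on $\T_p\Mt$, so this kernel is a connected unipotent subgroup. It is therefore algebraic, and we give $G^0$ the quotient structure. The representation $\Ad$ is algebraic because $\Ad\circ q$ is.
\end{proof}

From now on we view $G^0$ inside $\GL_d(\R)$ by a faithful algebraic representation.

\subsection{Structure of the deck group}

\begin{lemma}\label{lem:distal}
The eigenvalues of every $\gamma\in\Gamma_0$ have modulus one.
\end{lemma}

\begin{proof}
Lift $\gamma$ to $U\rtimes H^0$, take the Jordan decomposition there, and project it to $\gamma=\gamma_e\gamma_u\gamma_h$. The powers of a unipotent element of $U\rtimes H^0$ are $(\exp V_j,h^j)$, with $V_j$ polynomial in $j$ and $h$ unipotent. So $(\gamma_e^j\gamma_u^j)$ is tame by Lemma \ref{lem:m}.

A semisimple element of $U\rtimes H^0$ is conjugate to an element of $H^0$ \cite{Mo}, so the hyperbolic part $\gamma_h$ fixes a point $y$. Since $\gamma^j$ is an isometry, Lemma \ref{lem:tame} shows that $(\D_y\gamma_h)^{\pm j}$ is polynomially bounded. But $\D_y\gamma_h$ is diagonalizable with positive eigenvalues. It is thus the identity, and $\gamma_h=\mathrm{id}$.
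\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nil}]
We first recall the classical argument showing that $\Gamma_0$ is virtually nilpotent. Put it in block triangular form over $\mathbb{C}$, with irreducible diagonal blocks. Each block has bounded traces by Lemma \ref{lem:distal}, so it is bounded by Burnside's theorem, and may be taken unitary. By Zassenhaus's lemma \cite[Chapter VIII]{Ra}, $\GL_d(\mathbb{C})$ has an open neighbourhood $\Omega$ of the identity such that discrete groups generated by elements of $\Omega$ are nilpotent. The elements of $\Gamma_0$ whose block diagonal part lies in $\Omega$ generate a subgroup of finite index, and finitely many of them suffice to generate it. Conjugation by a block scalar matrix moves these generators into $\Omega$, so this subgroup is nilpotent.

The Zariski identity component of the Zariski closure of $\Gamma_0$ is therefore a product $T\times N$ of a torus and a unipotent group. The torus is compact, because the diagonal blocks are unitary. Put $\Delta=\Gamma_0\cap(T\times N)$. This group is torsion-free, as it acts freely on the contractible manifold $Z_0$. Its projection to $N$ is thus injective. The image is discrete and Zariski dense, hence a cocompact lattice \cite[Chapter II]{Ra}.

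So $\Delta$ is cocompact in $T\times N$, which consequently acts properly on $\Mt$. Having no non-trivial compact subgroup, $N$ acts freely. The closed aspherical manifolds $\Delta\backslash N$ and $\Delta\backslash Z_0$ have the same dimension, so $N$ is transitive on $Z_0$. This proves (1), and (3) is clear from the construction.

For (2) and (4), it remains to show that $T$ is trivial. Evaluation at $p$ identifies $\Ad(F)|_\n$ with the restriction of $\D_pF$ to $\T_pZ_0$. An eigenvalue of modulus one occurs only when $f$ is conservative, on the line $E^c(p)$. In this case \eqref{eq:dtheta} shows that the invariant subspace $[\n,\n]$ is not contained in $\xi(p)$, so it contains that line. Hence $F$ acts hyperbolically on $\n/[\n,\n]\simeq\Delta^{\mathrm{ab}}\otimes\R$.

The normalizer of a torus in an algebraic group acts on it through a finite group, so some power $F^j$ centralizes $T$. The projection $\Delta\to T$ then factors through the finite group $\Delta^{\mathrm{ab}}/(F^j-1)\Delta^{\mathrm{ab}}$. Its image being Zariski dense, $T$ is trivial.
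\end{proof}

\section{Existence of an invariant volume}\label{sec:vol}

We now compare the descriptions that Proposition \ref{prop:nil} gives for $f$ and for $f^{-1}$.

\begin{proposition}\label{prop:cons}
The diffeomorphism $f$ is conservative.
\end{proposition}

In the rest of this section we assume that it is not, so that we are in the nilpotent case.

\begin{lemma}\label{lem:hyper}
$F$ contracts $E^c(p)$, and $\dim N=2n$. After replacing $F$ by a positive power, it preserves an $N$-orbit other than $Z_0$.
\end{lemma}

\begin{proof}
Conjugation by $F$ preserves the lattice $\Delta$, so the determinant of $\D_pF$ on $\T_pZ_0\simeq\n$ has modulus one. If $\lambda$ is the central eigenvalue, then $\det\D_pF=\lambda^{n+1}$ by \eqref{eq:levi}. As $\T_p\Mt/\T_pZ_0$ is a quotient of $E^s(p)$, we obtain $|\lambda|\leq1$, and thus $|\lambda|<1$. So $\Ad(F)|_\n$ is hyperbolic, with exactly $n$ expanding eigenvalues.

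Apply all of the above to $f^{-1}$, which has the same group $G$. We obtain a point $p'$, a lift $F'\in G^0$ of a positive power of $f$ fixing $p'$, and a group $N'$. The space $\T_{p'}(N'p')$ contains $E^s(p')\oplus E^c(p')$, and $\Ad(F')|_{\n'}$ has exactly $n$ contracting eigenvalues.

The center of $\g$ lies in $\g_0\subset\h$ and acts trivially on $\g/\h$, so it is zero. Proposition \ref{prop:nil}(4) then gives $N'=N$. After taking powers, $F$ and $F'$ lift the same power of $f$, that is $F'\in\Gamma_0F$. Since $\Gamma_0/\Delta$ is finite, further powers satisfy $F'\in\Delta F$. Inner automorphisms act trivially on the quotients of the lower central series, so $F$ and $F'$ now have the same eigenvalues on $\n$. Therefore $\dim\n=2n$.

Finally $F$ preserves $Np'$. This orbit is not $Z_0$, since its tangent spaces contain $E^s$ while those of $Z_0$ contain $E^u\oplus E^c$.
\end{proof}

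\begin{lemma}\label{lem:bounded}
There is $x\in\Mt\setminus Z_0$ whose full $F$-orbit is relatively compact in $\Mt$, and such that $F^j(x)\to p$ as $j\to+\infty$.
\end{lemma}

\begin{proof}
The quotient $N\backslash\Mt$ is a simply connected one-manifold. So $\Mt\simeq N\times\R$ equivariantly, with $p=(e,0)$. In these coordinates
\[
F(g,t)=(A(g)c(t),\bar F(t)),
\]
where $A$ is the hyperbolic automorphism of $N$ given by conjugation by $F$, and $c(0)=e$. The point $0$ is an attracting fixed point of $\bar F$, because $\T_p\Mt/\T_pZ_0$ is a quotient of $E^s(p)$. By Lemma \ref{lem:hyper}, $\bar F$ has another fixed point. Choose $t$ strictly between $0$ and an adjacent fixed point. Its full orbit is bounded, and tends to $0$ in the future.

The sequence $c_j=c(\bar F^j(t))$, $j\in\Z$, is bounded. We claim that the equation $g_{j+1}=A(g_j)c_j$ has a bounded solution. If $N$ is abelian, sum the usual geometric series in the stable and unstable subspaces of $A$. In general, solve modulo the center by induction, lift the solution to a bounded sequence, and correct it by solving an equation of the same type in the center.

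The point $x=(g_0,t)$ has a relatively compact orbit. Its $\omega$-limit set is a compact $A$-invariant subset of $N\times\{0\}$, so it is $\{p\}$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:cons}]
The vector field $a$ is $F$-invariant, and is bounded along the full orbit of $x$. It is therefore tangent to $E^c$ along this orbit.

Take a flow box of the central foliation around $p$. Since $a$ preserves $E^c$, it projects to a vector field on the space of plaques. This field vanishes at the plaque of $p$, with invertible linearization, so this zero is isolated. But it also vanishes at the plaques of the points $F^j(x)$, which converge to $p$. For large $j$, $F^j(x)$ thus lies on the central leaf of $p$. This leaf is contained in $Z_0$, because $E^c$ is tangent to the closed submanifold $Z_0$. This contradicts $x\notin Z_0$.
\end{proof}

\section{The reductive case}\label{sec:red}

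Here $G$ is transitive, and $\g=\s\oplus\R R$ with $\s$ semisimple.

\begin{proposition}\label{prop:red}
In the reductive case, the Reeb flow is Anosov, and its two strong distributions are $E^s$ and $E^u$ in some order. A positive power of $f$ is a time map of this flow.
\end{proposition}

The group $G/G^0$ is finite. Passing to a finite covering and to a power, we assume that $\Gamma$ and $\ft$ lie in $G^0$. Note that $H\cap G^0=H^0$, as $\Mt$ is simply connected.

\subsection{The isotropy group}

Let $\Theta\in\s$ represent $\theta_p|_\s$ for the Killing form. By \eqref{eq:dtheta}, the centralizer $\fl$ of $\Theta$ in $\s$ consists of the fields tangent to $E^c$ at $p$. Thus $\h=\{V-\theta_p(V)R : V\in\fl\}$ and $\xi(p)\simeq\s/\fl$.

Choose a Cartan involution of $\s$, a Cartan subspace $\fa$ containing the $\s$-component $a_1$ of $a$, and a stable Cartan subalgebra $\mathfrak t\oplus\fa$. By \eqref{eq:g0}, this subalgebra lies in $\fl$. Hence $\Theta=\Theta_{\mathfrak t}+\Theta_\fa$ belongs to it, and $\fl$ is the common centralizer of $\Theta_{\mathfrak t}$ and $\Theta_\fa$. In particular $\fl$ is stable under the Cartan involution. Put
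\[
\omega=\theta_p|_\fa,\qquad h(b)=\exp(b)\,\varphi^{-\omega(b)}\in H^0\quad(b\in\fa).
\]
The group $H^0$ acts faithfully on $\s$, with Lie algebra $\ad\fl$. It therefore has a Cartan decomposition $H^0=K\,h(\fa)\,K$ with $K$ compact. Let $W_H$ be its Weyl group, and $\mu_H\colon H^0\to\fa$ its Cartan projection to a closed chamber of $W_H$. We recall that
\begin{equation}\label{eq:cartan}
\|\mu_H(h_1hh_2)-\mu_H(h)\|\leq\|\mu_H(h_1)\|+\|\mu_H(h_2)\|.
\end{equation}

Let $W$ be the Weyl group of $(\s,\fa)$. For a restricted root $\alpha$, with reflection $s_\alpha$, put $c_\alpha=2\langle\omega,\alpha\rangle/\langle\alpha,\alpha\rangle$, so that
\[
\omega(b)-\omega(s_\alpha b)=c_\alpha\,\alpha(b).
\]
The weights of $\fa$ on $E^u(p)$ form a set $\Phi$ of restricted roots, all positive on $a_1$. Those on $E^s(p)$ form $-\Phi$. The set $\Phi$ spans $\fa^*$, since the isotropy representation is faithful. Every root with $c_\alpha\neq0$ belongs to $\pm\Phi$, since its root space meets $\fl$ trivially. Finally, $W_H$ permutes $\Phi$ and preserves the numbers $c_\alpha$.

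\subsection{Hyperbolicity of the Reeb flow}

Call a family of triples $(k,t,b)\in\Z\times\R\times\fa$ \emph{admissible} if there is a compact set $\Omega\subset G^0$ such that $\Gamma\ft^k\varphi^t$ meets $\Omega\,h(b)\,\Omega$ for every triple of the family. Then $\D_ph(b)$ is the differential of $f^k\varphi^t$ at some point, up to bounded isomorphisms preserving the splitting. So there are $\varepsilon>0$ and $C$ such that, throughout the family,
\begin{equation}\label{eq:adm}
\|b\|\leq C(|k|+|t|+1),\qquad \alpha(b)\geq\varepsilon k-C|t|-C\quad\text{for }\alpha\in\Phi,\ k\geq0 .
\end{equation}
For a representative of $w\in W$, we have $w\,h(b)\,w^{-1}=h(wb)\,\varphi^{\omega(wb)-\omega(b)}$. Consequently the transformation
\begin{equation}\label{eq:weyl}
(k,t,b)\longmapsto\big(k,\ t+\omega(b)-\omega(wb),\ wb\big)
\end{equation}
maps admissible families to admissible families.

For each $x\in M$, choose $g_x$ in a fixed compact subset of $G^0$ such that $g_xp$ lifts $x$. Define a cocycle $c(k,t,x)\in H^0$ by
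\[
\gamma\,\ft^k\varphi^t\,g_x=g_{f^k\varphi^t(x)}\,c(k,t,x)\qquad(\gamma\in\Gamma),
\]
and put $\beta(k,t,x)=\mu_H(c(k,t,x))$. The family of all triples $(k,t,\beta(k,t,x))$ is admissible. By \eqref{eq:cartan},
\begin{equation}\label{eq:lip}
\|\beta(k,t,x)-\beta(k',t',x)\|\leq C(|k-k'|+|t-t'|+1).
\end{equation}
Again by \eqref{eq:cartan}, in any admissible family, $b$ is at bounded distance from a $W_H$-conjugate of some $\beta(k,t,x)$.

\begin{lemma}\label{lem:growth}
We have $c_\alpha\neq0$ for every $\alpha\in\Phi$. In any admissible family of triples $(0,t,b)$,
\[
-\sgn(t)\,c_\alpha\,\alpha(b)\geq|t|-C\qquad\text{for all }\alpha\in\Phi .
\]
\end{lemma}

\begin{proof}
Let $\alpha\in\Phi$, $x\in M$ and $k\geq0$. Put $b(t)=\beta(k,t,x)$ and $\tau(t)=t+c_\alpha\alpha(b(t))$. By \eqref{eq:lip}, $|\tau(t+1)-\tau(t)|\leq C_1$, with $C_1$ independent of $k$, $t$ and $x$. Apply \eqref{eq:adm} to the triples $(k,t,b(t))$, and to their images under \eqref{eq:weyl} for $w=s_\alpha$. This gives
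\[
\alpha(b(0))\geq\varepsilon k-C,\qquad \alpha(b(t))\leq-\varepsilon k+C|\tau(t)|+C .
\]
We can thus fix $k$, independently of $x$, so that
\begin{equation}\label{eq:signs}
\alpha(b(0))>0,\qquad\text{and}\qquad \alpha(b(t))<0\ \text{ whenever }|\tau(t)|\leq C_1 .
\end{equation}
Taking $t=0$ shows that $c_\alpha\neq0$.

Suppose $c_\alpha>0$, so that $\tau(0)>0$. If $t\leq0$ and $\tau(t)>0$, then $c_\alpha\alpha(b(t))=\tau(t)-t>0$. By \eqref{eq:signs} we get $\tau(t)>C_1$, and so $\tau(t-1)>0$. By induction, $c_\alpha\alpha(b(t))>|t|$ for all integers $t\leq0$. As $k$ is fixed, \eqref{eq:lip} gives the required inequality for $b=\beta(0,t,x)$ and all real $t\leq0$. If $c_\alpha<0$, the same argument gives it for $t\geq0$.

The other sign of $t$ follows because $\beta(0,-t,\varphi^t(x))$ is $W_H$-conjugate to $-\beta(0,t,x)$. The remark following \eqref{eq:lip} extends the inequality to any admissible family.
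\end{proof}

\begin{lemma}\label{lem:rank}
$\dim\fa=1$.
\end{lemma}

\begin{proof}
Take $b=\beta(0,t,x)$ with $|t|$ large, so that $\|b\|$ is large. By \eqref{eq:adm}, each of the triples \eqref{eq:weyl} has a time component of large absolute value. Apply Lemma \ref{lem:growth} to them. We obtain, for each $\omega'\in W\omega$, that the numbers $\langle\omega',\alpha\rangle\,\alpha(b)$ are all positive or all negative, where $\alpha$ ranges over the roots not orthogonal to $\omega'$.

So if $\mathcal C$ is a closed chamber of $W$ containing $b$, the vector dual to $\omega'$ lies in $\mathcal C$ or in $-\mathcal C$. An orbit of $W$ meets each closed chamber once, so $W\omega$ has at most two elements. They sum to zero and $\omega\neq0$, hence $W\omega=\{\pm\omega\}$. For $\alpha\in\Phi$ we have $c_\alpha\neq0$, so $s_\alpha\omega=-\omega$, and $\alpha$ is proportional to $\omega$. Since $\Phi$ spans $\fa^*$, the lemma follows.
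\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
The elements of $\Phi$ are now positively proportional, so the numbers $c_\alpha$, $\alpha\in\Phi$, have the same sign. By Lemma \ref{lem:growth}, the flow uniformly contracts one of $E^s$, $E^u$, and uniformly expands the other. It is thus Anosov.

Fix $x\in M$. For each $k$, there is $t_k$ such that the restriction of $\D_x(f^k\varphi^{t_k})$ to $E^u$ has norm one. Then $\beta(k,t_k,x)$ is bounded. So for suitable $\gamma_k\in\Gamma$, the elements $\gamma_k\ft^k\varphi^{t_k}$ stay in a compact subset of the closed subgroup $\mathrm{Nor}_G(\Gamma)$. Two of them lie in the same connected component of this subgroup.

The Lie algebra of $\mathrm{Nor}_G(\Gamma)$ consists of fields that descend to $M$. They are invariant under the Anosov flow, hence tangent to $E^c$, hence multiples of $R$. Therefore $f^{k-k'}=\varphi^t$ for some $k>k'$ and some $t$.
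\end{proof}

\section{The central distribution in dimension three}\label{sec:three}

In this section $f$ satisfies the hypotheses of Theorem \ref{thm:B}, so that $E^c$ is \emph{a priori} only continuous.

\begin{proposition}\label{prop:three}
The distribution $E^c$ is smooth.
\end{proposition}

Put $\lambda^*_k(x)=\|\D_xf^k|_{E^*}\|$. By \eqref{eq:levi}, $\lambda^c_k$ is uniformly comparable to $\lambda^s_k\lambda^u_k$, and $(\lambda_k^c)^2$ to the Jacobian of $f^k$. Hence
\begin{equation}\label{eq:L2}
\sup_{k\in\Z}\int_M(\lambda^c_k)^2<\infty .
\end{equation}
This estimate will replace recurrence.

\subsection{Flatness}

We use the following classical facts, for which we refer to \cite[\S2.3]{MM}. The Lagrangian contact structure $(E^s,E^u)$ has two harmonic curvatures. They are sections of $(E^{s*})^{\otimes3}\otimes E^{u*}$ and of $E^{s*}\otimes(E^{u*})^{\otimes3}$, invariant under automorphisms. If both vanish, there is a developing map $\delta=(m,\ell)$ from $\Mt$ to the space of pairs formed by a point of $\RP$ and a projective line through it. It is a local diffeomorphism, with $\ker\D m=E^s$ and $\ker\D\ell=E^u$. It intertwines each automorphism of $\Mt$ with an element of $\mathrm{PGL}_3(\R)=\mathrm{SL}_3(\R)$.

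By invariance, the norm of the first curvature is at most $C(\lambda^s_k)^2\lambda^c_k$ for all $k$. By \eqref{eq:L2}, this bound tends to $0$ in $L^2$ as $k\to+\infty$. So the first curvature vanishes, and the second one does too, using $f^{-1}$.

The holonomy of $\delta$ defines a flat bundle $\V$ of rank three over $M$, to which $f$ lifts as a flat automorphism $\hat f$. We view $m\subset\ell$ as invariant subbundles of $\V$. Let $B(x)$ be the projective line through $m(x)$ tangent to $\D m(E^c(x))$. Dually, let $A(x)$ be the point of $\ell(x)$ whose pencil of lines is tangent to $\D\ell(E^c(x))$. Since $E^c$ is transverse to $\xi$, we have $B\neq\ell$ and $A\neq m$. We thus obtain a continuous invariant splitting $\V=A\oplus B$, with
\begin{equation}\label{eq:AB}
E^u\simeq\Hom(m,A),\qquad E^s\simeq\Hom(A,B/m).
\end{equation}
The map $A$ determines $E^u\oplus E^c$, and $B$ determines $E^s\oplus E^c$. Projective duality, combined with $f\mapsto f^{-1}$, exchanges $A$ and $B$. So it suffices to prove that $A$ is smooth.

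\begin{lemma}\label{lem:leaves}
The map $A$ is constant on $\F^u(x)$, and $m$ is a diffeomorphism from this leaf onto $\ell(x)\setminus\{A(x)\}$. The map $B$ is constant on $\F^s(x)$, and $\ell$ is a diffeomorphism from this leaf onto the set of lines through $m(x)$ other than $B(x)$.
\end{lemma}

\begin{proof}
By \eqref{eq:AB}, $\hat f$ acts on $\Hom(A,B)$ by a triangular cocycle with uniformly contracting diagonal entries, so it uniformly contracts this bundle. Thus $B(x)$ is the set of vectors $v$ with $\|\hat f^kv\|/\|\hat f^k_x\|\to0$. This condition is invariant under flat transport along $\F^s(x)$, so $B$ is constant on stable leaves. By duality, $A$ is constant on unstable leaves.

Hence $m$ is a local diffeomorphism from the line $\F^u(x)$ to the affine line $\ell(x)\setminus\{A(x)\}=\Hom(m(x),A(x))$, and it is injective. By compactness, its image contains a ball around $0$ of radius independent of $x$. These maps are equivariant, and $\hat f$ uniformly expands $\Hom(m,A)$, so they are onto. The last claim is dual.
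\end{proof}

\subsection{The space of stable leaves}

Let $Q$ be the space of stable leaves of $\Mt$. The map $m$ induces a local homeomorphism $Q\to\RP$, and $B$ a continuous map on $Q$.

The space $Q$ is Hausdorff. Indeed, suppose that $q_j$ converges to both $q$ and $q'$. Choose a line through $m(q)=m(q')$ other than $B(q)$ and $B(q')$. By Lemma \ref{lem:leaves}, it determines $x\in q$ and $x'\in q'$ with $\delta(x)=\delta(x')$. The local inverses of $\delta$ give points $x_j\to x$ and $x_j'\to x'$ of $q_j$ with $\delta(x_j)=\delta(x_j')$. As $\delta$ is injective on $q_j$, we get $x=x'$. In particular, lifts of paths from $\RP$ to $Q$ are unique.

\begin{lemma}\label{lem:area}
The map $B$ is not injective on any non-empty open subset of $Q$.
\end{lemma}

\begin{proof}
Let $B_0$ be a smooth plane subbundle of $\V$ transverse to $A$, and put $B_k=\hat f^{-k}B_0$. We view these bundles as smooth maps from $\Mt$ to the dual projective plane. In the affine charts $\Hom(B,A)$, the map $\hat f^{-k}$ from the fiber of $f^k(x)$ to that of $x$ is linear and exponentially contracting. Its determinant is comparable to $\lambda^s_k(x)/\lambda^u_k(x)$. So $B_k\to B$ locally uniformly. Since $\|\Lambda^2\D f^k\|\leq C\lambda^c_k\lambda^u_k$, on compact sets we also have
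\[
\|\Lambda^2\D B_k\|\leq C\lambda^s_k\lambda^c_k,
\]
which tends to $0$ in $L^2$ by \eqref{eq:L2}.

Suppose that $B$ is injective on an open set. Take a small compact foliation box $\Sigma\times[0,1]$ of $\F^s$ over this set, $\Sigma$ being a disc. Then $B$ restricts to the same embedding on all the discs $\Sigma\times\{t\}$. By a degree argument, for large $k$ all the sets $B_k(\Sigma\times\{t\})$ contain a fixed open set. By the area formula, the integral of $\|\Lambda^2\D B_k\|$ over the box is then bounded away from zero, a contradiction.
\end{proof}

\begin{lemma}\label{lem:ends}
The projection to $Q$ of an unstable leaf has no limit at either end.
\end{lemma}

\begin{proof}
Suppose that the projection of $\F^u(x)$ tends to $q$ at one end. Then $m(q)=A(x)$, and we claim that $B(q)=\ell(x)$. Otherwise there is $y\in q$ with $\ell(y)=\ell(x)$. Near $q$, the projections of $\F^u(x)$ and $\F^u(y)$ both follow the lift of $\ell(x)$, so some stable leaf meets both. As $\ell$ is injective on that leaf, $\F^u(x)=\F^u(y)$. This gives $m(y)=A(y)$, which is absurd.

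The corresponding closed segment of $\ell(x)$, from $m(x)$ to $A(x)$, lifts to $Q$. Since $Q$ is Hausdorff, a neighbourhood $O$ of this lift is mapped homeomorphically by $m$ onto a neighbourhood of the segment. For $\ell'$ near $\ell(x)$, choose continuously $x'$ near $x$ with $\ell(x')=\ell'$. By uniqueness of lifts, the projection of $\F^u(x')$ tends at one end to the point $q(\ell')\in O$ lying over $A(x')$. By the claim, $B(q(\ell'))=\ell'$. The map $\ell'\mapsto q(\ell')$ is thus continuous and injective, so its image is open by invariance of domain. But $B$ is injective on this image, contradicting Lemma \ref{lem:area}.
\end{proof}

\begin{lemma}\label{lem:straight}
For every $x$, the set $A(\F^s(x))$ lies on a projective line that does not contain $m(x)$.
\end{lemma}

\begin{proof}
Choose affine coordinates $(v,w)$ on $\RP\setminus B(x)$, in which the lines through $m(x)$ are vertical. By Lemma \ref{lem:leaves}, $A(\F^s(x))$ is the graph of a continuous function $c\colon\R\to\R$. Moreover, the unstable leaves through $\F^s(x)$ define a continuous lift $\sigma\colon O^+\to Q$ of the region $O^+=\{w>c(v)\}$.

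Suppose that $c$ is not concave. Then some $z\in O^+$ lies strictly below a chord of the graph. Every line through $z$ nearly parallel to this chord meets the graph on both sides of $z$. Choose such a line other than $B(\sigma(z))$. By Lemma \ref{lem:leaves}, it lifts to $Q$ through $\sigma(z)$ once a single point is removed. So on at least one side, the segment from $z$ to the first intersection $z_1$ with the graph lifts entirely. Along this segment, $\sigma$ tends to a point $q$ over $z_1$.

Let $\sigma'$ be the local inverse of $m$ with $\sigma'(z_1)=q$. Take it defined on an open rectangle around $z_1$, narrow enough for its intersection with $O^+$ to be connected. Then $\sigma=\sigma'$ on this intersection. So $\sigma$ also tends to $q$ along the vertical ray ending at $z_1$, which contradicts Lemma \ref{lem:ends}.

Thus $c$ is concave. The same argument in $\{w<c(v)\}$ shows that it is convex, hence affine.
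\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
Choose affine coordinates $(v,w)$ centered at $m(x)$, with $\ell(x)=\{w=0\}$. Near $x$ we use the coordinates $(v_0,r,s)$ defined by $\ell=\{w=rv+s\}$ and $m=(v_0,rv_0+s)$. The point $A$ depends only on $(r,s)$. It is determined by the inverse $\psi(r,s)$ of its $v$-coordinate, which is finite near $x$.

The stable plaques in $\{v_0=0\}$ are the lines $s=\mathrm{const}$, and Lemma \ref{lem:straight} says that $\psi$ is affine in $r$ along them. So $\psi(r,s)=\psi_0(s)+r\psi_1(s)$. For a small $\varepsilon\neq0$, the stable plaques in $\{v_0=\varepsilon\}$ are the lines $\varepsilon r+s=\mathrm{const}$. By the same lemma, $\psi$ is smooth along each of them. Two of these lines give two independent linear equations for $\psi_0(s)$ and $\psi_1(s)$, whose coefficients are smooth in $s$. Hence $\psi$ is smooth, and so is $A$.
\end{proof}

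\section{Conclusion}\label{sec:concl}

\subsection{End of the proof of Theorem \ref{thm:A}}

By Propositions \ref{prop:cons} and \ref{prop:mautner}, the diffeomorphism considered from Section \ref{sec:conn} on has a unique absolutely continuous invariant probability, which is an ergodic smooth volume. By uniqueness, it descends to an ergodic invariant volume for the original diffeomorphism. The group $G$ is transitive, and $G/G^0$ is finite.

In the nilpotent case, Proposition \ref{prop:nil} identifies $\Mt$ with $N$, and the distributions are left-invariant. The lattice $\Delta$ has finite index in $\Gamma$. A power of $\ft$ lies in $G^0$, so it normalizes $N$ and $\Delta$, and induces an affine automorphism of $\Delta\backslash N$. By \eqref{eq:dtheta}, the center of $\n$ is contained in the line $E^c(p)$. It is equal to this line because it is non-zero. This is the second alternative.

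In the reductive case, Proposition \ref{prop:red} applies. If we had to pass to a double cover in Section \ref{sec:conn}, its deck involution would send $\theta$ to $-\theta$. It would reverse the Anosov flow while preserving $E^s$, which is impossible. So the Reeb flow is defined on the original manifold, and a positive power of $f$ is one of its time maps, necessarily at a non-zero time. Its stable and unstable distributions are smooth, so it is algebraic by Theorem \ref{thm:BFL}. This is the first alternative. \qed

\subsection{Proof of Theorem \ref{thm:B}}

By Proposition \ref{prop:three}, $E^c$ is smooth. By Theorem \ref{thm:A}, $f$ preserves a smooth volume, so every point is non-wandering. A contact three-manifold is orientable, so all the hypotheses of Theorem \ref{thm:MM} are satisfied. \qed

\begin{thebibliography}{HHU}

\bibitem[AM]{AM} S. Allout and K. Moghaddamfar, \emph{On partially hyperbolic diffeomorphisms in dimension three via a notion of autonomous dynamics}, arXiv:2110.01735.

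\bibitem[Al]{Al} U. N. Matos de Almeida, \emph{Some Anosov actions which are affine}, arXiv:2003.03883.

\bibitem[BFL]{BFL} Y. Benoist, P. Foulon and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992), 33--74.

\bibitem[BL]{BL} Y. Benoist and F. Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. 111 (1993), 285--308.

\bibitem[BDV]{BDV} C. Bonatti, L. D\'iaz and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem[CPH]{CPH} P. Carrasco, E. Pujals and F. Rodriguez Hertz, \emph{Classification of partially hyperbolic diffeomorphisms under some rigid conditions}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem[FMV]{FMV} E. Falbel, M. Mion-Mouton and J. M. Veloso, \emph{Cartan connections and path structures with large automorphism groups}, arXiv:2105.02090.

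\bibitem[Gh]{Gh} \'E. Ghys, \emph{Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 251--270.

\bibitem[Gr]{Gr} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, 1988.

\bibitem[HHU]{HHU} F. Rodriguez Hertz, J. Rodriguez Hertz and R. Ures, \emph{Center-unstable foliations do not have compact leaves}, Math. Res. Lett. 23 (2016).

\bibitem[Kan]{Kan} M. Kanai, \emph{Geodesic flows of negatively curved manifolds with smooth stable and unstable foliations}, Ergodic Theory Dynam. Systems 8 (1988), 215--239.

\bibitem[KT]{KT} F. Kassel and N. Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.

\bibitem[Kat]{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

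\bibitem[Ko]{Ko} S. Kobayashi, \emph{Transformation groups in differential geometry}, Springer, 1972.

\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms, I}, Ann. of Math. 122 (1985), 509--539.

\bibitem[LXZ]{LXZ} M. Leguil, D. Xu and J. Zhang, \emph{Extremal distributions of partially hyperbolic systems: the Lipschitz threshold}, arXiv:2604.01100.

\bibitem[MM]{MM} M. Mion-Mouton, \emph{Partially hyperbolic diffeomorphisms and Lagrangian contact structures}, arXiv:2002.10720.

\bibitem[Mo]{Mo} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956), 200--221.

\bibitem[PS]{PS} Ya. Pesin and Ya. Sinai, \emph{Gibbs measures for partially hyperbolic attractors}, Ergodic Theory Dynam. Systems 2 (1982), 417--438.

\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[SV]{SV} R. Spatzier and K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. 37 (2024).

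\bibitem[Su]{Su} H. J. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. 180 (1973), 171--188.

\end{thebibliography}

\end{document}
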